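\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PGL}{\mathrm{PGL}}\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PU}{\mathrm{PU}}\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\St}{\mathrm{St}}\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\mc}{\mathcal}\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Gal}{Gal}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assm}[thm]{Assumption}
\numberwithin{equation}{section}

\title[Ramanujan Cayley Graphs of Large Lie Rank]{Ramanujan Cayley Graphs of Arbitrarily Large Lie Rank from Unitary Groups over Function Fields}
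\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The classical Ramanujan Cayley graphs all come from the groups $\PSL_2$. We construct such graphs on finite groups of Lie type of arbitrarily large rank. For every prime power $q$ and every $n$ divisible by $4$, we obtain an infinite family of $(q^n+1)$-regular Ramanujan Cayley graphs of almost simple groups $\PSL_n(q^e).2$. We also obtain subsets of fixed size $k$ in simple linear and unitary groups whose norm in every non-trivial irreducible representation is at most $2\sqrt{k-1}$.

The first part of the paper proves a Ramanujan theorem for certain unitary groups over function fields which have no anisotropic place, at a place where the group is $\GL_2$ of a division algebra. The second part finds in one such group a lattice that acts simply transitively and whose generators are given by a closed formula.
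\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and Motivation}
A finite connected $k$-regular graph is \emph{Ramanujan} if all its eigenvalues other than $\pm k$ have absolute value at most $2\sqrt{k-1}$. By the Alon--Boppana theorem, no infinite family does better. The first infinite families, due to Lubotzky--Phillips--Sarnak \cite{LPS}, Margulis \cite{Mar} and Morgenstern \cite{Mor}, are Cayley graphs of $\PSL_2$ or of its index-two extension $\PGL_2$. Ramanujan graphs of every degree are now known to exist \cite{MSS,HMY}, but these later methods do not produce Cayley graphs.

It is therefore natural to ask which groups can be optimal expanders. All non-abelian finite simple groups are expanders for suitable generators. Yet Breuillard and Lubotzky \cite[Problems 3.1(c)]{BL} point out that Ramanujan generators of fixed size are known only for subfamilies of the groups $\SL_2(p^e)$, and they ask about other groups.

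Ramanujan complexes give Cayley graphs of groups of higher rank \cite{CS,LSV}, but these contain many short cycles and do not form families of Ramanujan graphs. The Cayley bigraphs of \cite{EFMP} come from unitary groups in three variables and have two different degrees. To imitate \cite{LPS} in large rank, one needs an arithmetic lattice that acts on a regular tree, is simply transitive, and satisfies the Ramanujan conjecture.

A suitable tree is that of $\GL_2(D)$, where $D$ is a local division algebra of large degree. First \cite{Fir} showed that it has Ramanujan quotients in positive characteristic. The difficulty is to meet the other two requirements together. The usual way to exclude non-tempered representations is to make the group anisotropic at an extra finite place, as for the super-definite unitary groups of Dalal--M\'inguez--Zou \cite{DMZ}, and this makes the covolume large. Over number fields, their explicit construction is confined to at most five variables. They suggest looking for unitary groups of class number one in high rank over function fields. They also note that the available Langlands correspondence there controls ramified places only up to semisimplification.

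\subsection{Our Contribution}
For $e\ge3$, let $L_e$ be the simple group $\PSL_n(q^e)$ if $e$ is even and $\PSU_n(q^e)$ if $e$ is odd. Let $\hat L_e$ be $\PGL_n(q^e)$ or $\PU_n(q^e)$ respectively.

\begin{thm}\label{thm:main}
Let $q$ be a prime power, let $n$ be a positive multiple of $4$, and put $k=q^n+1$. For every $e\ge3$ there is a group $L_e\subseteq H_e\subseteq\hat L_e$ with the following properties.
\begin{enumerate}
\item $H_e=L_e$ if $\gcd(n,q+1)=1$, and also if $2n\mid e$.
\item $H_e$ has an explicit subset $S$ of size $k$ such that
\[
\Big\|\sum_{s\in S}\rho(s)\Big\|\le2\sqrt{k-1}
\]
for every non-trivial irreducible unitary representation $\rho$ of $H_e$.
\item If $e$ is even, then $H_e$ has index two in an almost simple group whose Cayley graph with respect to $k$ explicit involutions is a bipartite Ramanujan graph.
\end{enumerate}
\end{thm}

For example, there are $257$-regular Ramanujan Cayley graphs on groups $\SL_8(4^f).2$ for all $f\ge2$.

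Our unitary group has no anisotropic place, so the argument of \cite{DMZ} is not available even in principle. Its replacement is Theorem \ref{thm:ram}. We first show that a non-tempered representation of $\GL_2(D)$ other than a character can arise only from an Arthur parameter $\tau[d]$ with $\{\dim\tau,d\}=\{2,n/2\}$. We then show that, when $4\mid n$, such a parameter is incompatible with our level at a place where the group is not quasi-split. This last obstruction is not always visible in the semisimplified parameter. We detect it by proving that a local component of a square-integrable automorphic representation would fail to be unitary.

Several of the ideas have precedents. Level structures that exclude non-tempered packets appear for $U(3)$ in \cite{EP,EFMP}. Temperedness is deduced from V.~Lafforgue's parameters in \cite{ST,CH}, and recently in \cite{OAI}; these works concern split groups. Our bound on monodromy follows Salmon \cite{Sal}. Lengthening an Arthur block by a residue of Eisenstein series is a method of M\oe glin \cite{Moe}, and our test for non-unitarity is in the spirit of Atobe--M\'inguez \cite{AM}. Our lattice is modelled on that of Cartwright--Steger \cite{CS}, and its generators on Wall's factorization of isometries into reflections.

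\subsubsection{Explicitness}
No norm equation has to be solved. Let $b$ generate $\F_{q^n}^\times$, and let $\varphi$ be an invertible variable with $\varphi a=a^q\varphi$ for $a\in\F_{q^n}$. For $\ell=[x:y]\in\mathbb P^1(\F_{q^n})$, put
\begin{equation}\label{eq:gens}
\begin{gathered}
\Phi=\begin{pmatrix}0&b^{-1}\\ b&0\end{pmatrix}\varphi,\qquad
P_\ell=\frac1{bx^{q+1}-b^{-1}y^{q+1}}\begin{pmatrix}x\\ y\end{pmatrix}\begin{pmatrix}bx^q&-b^{-1}y^q\end{pmatrix},\\
r_\ell=P_\ell\Phi+(1-P_\ell)\Phi^{-1}.
\end{gathered}
\end{equation}
The involutions in Theorem \ref{thm:main} are the $r_\ell$, taken modulo a polynomial in $\varphi^n$ and modulo scalars. The set $S$ is $\{r_\ell r_{\ell_0}\}$ for a fixed $\ell_0$.

\subsubsection{Possible Extensions}
We do not obtain \emph{symmetric} Ramanujan sets in the simple groups themselves. As for the bipartite graphs of \cite{LPS}, the Cayley graph lives on an extension of index two. The groups $\SL_3(p)$ and $\mathrm{Alt}(n)$ named in \cite{BL} are not treated. For $n\equiv2\pmod4$, we prove the Ramanujan bound apart from one possible exceptional absolute value (Theorem \ref{thm:graphs}).

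\subsubsection{Conditionality}
The proofs use no conjecture and no endoscopic classification. They rely on the results recalled in \S\ref{sec:background}, among which \cite{FS,LH,EX} are cited as preprints.

\subsection{Notation}
We write $\nu=|\Nrd|$ for the normalized absolute value of the reduced norm, and $\times$ and $\rtimes$ for normalized parabolic induction. Characters of Weil groups and of multiplicative groups are identified by class field theory, and are pulled back to division algebras by $\Nrd$. If $\chi$ is unitary and $y$ is real, the \emph{exponent} of $\chi\nu^y$ is $y$. We put
\[
\tau[d]=\tau\nu^{(d-1)/2}\oplus\tau\nu^{(d-3)/2}\oplus\dots\oplus\tau\nu^{-(d-1)/2}.
\]
The Weil--Deligne representation $\St_a$ has semisimplification $1[a]$ and a single Jordan block. We fix an isomorphism $\overline{\mathbb Q}_l\cong\mathbb C$, with $l$ different from the characteristic.

\part{General Theory}

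\section{Background Material}\label{sec:background}

\subsection{Local Representations}
An irreducible representation of a general linear group over a local division algebra is determined by its \emph{Langlands data}. This is a multiset of representations $\delta_i\nu^{y_i}$ with $\delta_i$ square-integrable and $y_i$ real. For a unitary group, the data consist of such a multiset with all $y_i>0$, together with a tempered representation of a smaller unitary group.

The following is part of the classification of the unitary dual.

\begin{thm}[\cite{Tad,BHLS}]\label{thm:tadic}
Let $D$ be a central division algebra of degree $m\ge1$ over a non-Archimedean local field. Suppose that the Langlands data of an irreducible unitary representation of $\GL_N(D)$ consist of characters of $D^\times$. Then they are a union of strings
\[
\{\chi\nu^{m(y+j)}: j=-\tfrac{d-1}2,-\tfrac{d-3}2,\dots,\tfrac{d-1}2\},\qquad \chi\text{ unitary},\quad |y|<\tfrac12 .
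\]
\end{thm}

\begin{lem}\label{lem:langlands}
Let $\Pi$ be an irreducible representation of a local unitary group. Let $u$ be an irreducible representation of a general linear group with Langlands data $\{\nu^{y_i}\}$, where all $y_i\ne0$. Then $u\rtimes\Pi$ has a subquotient whose Langlands data are those of $\Pi$ together with the $\nu^{|y_i|}$.
\end{lem}

\begin{proof}
Measure Langlands data by the Euclidean norm of their vector of exponents. In a standard module, every constituent other than the Langlands quotient has smaller norm \cite[XI.2.13]{BW}. Let $\Sigma_u$ and $\Sigma_\Pi$ be the standard modules of $u$ and $\Pi$. The required representation occurs in $\Sigma_u\rtimes\Sigma_\Pi$, which has the same constituents as its standard module. If $u'\otimes\Pi'$ is a constituent of $\Sigma_u\otimes\Sigma_\Pi$ other than $u\otimes\Pi$, all constituents of $u'\rtimes\Pi'$ have too small a norm.
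\end{proof}

\subsection{Parameters}
Let $E/F$ be a separable quadratic extension of global function fields. Let $G$ be an anisotropic inner form of the associated unitary group in $n$ variables, and let $\pi$ be an automorphic representation of $G$. Then $\pi$ is unitary and cuspidal. We use four results.

\smallskip\noindent\textbf{(P1)} \cite[\S12]{VLaf}. For a finite set $I$ and a representation $W$ of $({}^LG)^I$, there is a $\Gal_F^I$-module $H_{I,W}$ inside the compactly supported cohomology of the geometric generic fibre of a stack of shtukas. It is functorial in $W$, and its restriction to the diagonal $\Gal_F$ is $H_{\{1\},W|_{{}^LG}}$. The resulting excursion operators decompose the space of automorphic forms according to semisimple parameters. Choose a parameter in whose summand $\pi$ occurs. Its restriction to $\Gal_E$ is a semisimple, conjugate self-dual representation $\sigma$ of dimension $n$. At almost all places, $\sigma$ matches the base change of the Satake parameter of $\pi$.

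\smallskip\noindent\textbf{(P2)} \cite{LLaf,Del}. We can write $\sigma=\bigoplus_i\tau_i\nu^{x_i}$, with $x_i$ real and $\tau_i$ irreducible and pure of weight $0$. Each $\tau_i$ corresponds to a unitary cuspidal representation of a general linear group, compatibly at all places. At every place, the Frobenius-semisimple Weil--Deligne representation of $\tau_i$ is a sum of \emph{blocks} $\phi\otimes\St_a$ with $\phi$ irreducible and bounded. We call $a$ the \emph{length} of the block.

\smallskip\noindent\textbf{(P3)} \cite{GL}, \cite[Theorem A]{LH}. At every place $v$, the semisimplification of the local parameter is the Fargues--Scholze parameter of $\pi_v$. The latter is compatible with parabolic induction, products, class field theory, central characters, and homomorphisms that induce isomorphisms of adjoint groups \cite[IX.0.5]{FS}. For the units of a division algebra, it is the semisimplification of the usual parameter \cite[IX.7.4]{FS}.

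\smallskip\noindent\textbf{(P4)} \cite{EX}; see \cite{Sal} for split groups. Let $\Sht$ be the stack of shtukas with one leg for a parahoric model of $G$, with a level structure away from $v$. Let $\mc S_W$ be the Satake sheaf on its generic fibre attached to a representation $W$ of ${}^LG$. Then nearby cycles at $v$ commute with direct image with compact support. That is, the canonical inertia-equivariant map
\[
H_c^*(\Sht_{\bar v},R\Psi\mc S_W)\longrightarrow H_c^*(\Sht_{\bar\eta},\mc S_W)
\]
is an isomorphism.

\section{A Ramanujan Theorem}\label{sec:ram}

\subsection{Statement}
\begin{assm}\label{a:main}
Let $B$ be a central division algebra of degree $m\ge2$ over $E$ with an involution of the second kind. Let $G=U(V)$ for a non-degenerate Hermitian space $V$ of rank $2$ over $B$, and put $n=2m$. We assume:
\begin{enumerate}
\item There is a split place $v_0=w_0\bar w_0$ such that $D=B_{w_0}$ is a division algebra, and $B$ is split away from $w_0$ and $\bar w_0$.
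\item There is an inert place $v_1$ at which $G$ is not quasi-split.
\end{enumerate}
\end{assm}

Thus $G_{v_0}=\GL_2(D)$. The group $G_{v_1}$ is the unitary group of the sum of $m-1$ hyperbolic planes and an anisotropic plane $V_0$. An isotropic vector in $V$ would give a totally isotropic subspace of dimension $m$ at $v_1$, so $G$ is anisotropic.

Let $\mc L$ be a Hermitian lattice at $v_1$ of colength one in its dual $\mc L^\#$. Its stabilizer $K'_{v_1}$ is a special parahoric subgroup. Let $K_{v_1}$ be the kernel of the action of $K'_{v_1}$ on the line $\mc L^\#/\mc L$.

A unitary representation of $\GL_2(D)$ that is irreducible and has a $\GL_2(\mc O_D)$-fixed vector is tempered, or a character, or a complementary series
\begin{equation}\label{eq:compl}
\chi\nu^s\times\chi\nu^{-s},\qquad \chi\text{ unitary and unramified},\quad 0<s<m/2.
\end{equation}

\begin{thm}\label{thm:ram}
Under Assumption \ref{a:main}, let $\pi$ be an automorphic representation of $G$ with a non-zero vector fixed by $\GL_2(\mc O_D)\times K_{v_1}$. If $m$ is even, then $\pi_{v_0}$ is tempered or a character. If $m$ is odd, the only further possibility is \eqref{eq:compl} with $s=1/2$.
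\end{thm}

For the rest of this section, fix such a $\pi$ and its parameter $\sigma=\bigoplus\tau_i\nu^{x_i}$.

\subsection{The Parameter at the Inert Place}
Choose a character $\omega$ of $K'_{v_1}/K_{v_1}$ that occurs in $\pi_{v_1}$. We can write $\mc L$ as the sum of a self-dual hyperbolic lattice and the lattice in $V_0$ with form $\langle1,\varpi\rangle$, where $\varpi$ is a uniformizer. Then $U(V_0)\subseteq K'_{v_1}$. On an Iwahori subgroup, $\omega$ is a character of depth zero. By \cite[\S6]{MP}, $\pi_{v_1}$ is a subquotient of
\[
\chi_1\times\dots\times\chi_{m-1}\rtimes\omega|_{U(V_0)}
\]
with the $\chi_i$ unramified. By (P3),
\begin{equation}\label{eq:v1}
\sigma_{v_1}^{\mathrm{ss}}=\phi_\omega\oplus\bigoplus_{i=1}^{m-1}(\chi_i\oplus\chi_i^{-1}),
\end{equation}
where $\phi_\omega$ is the two-dimensional base change of the parameter of $\omega|_{U(V_0)}$.

\begin{lem}\label{lem:omega}
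If $\omega=1$, then $\phi_\omega=\nu^{1/2}\oplus\nu^{-1/2}$. Otherwise $\phi_\omega$ is bounded, and some irreducible representation of inertia occurs exactly once in $\sigma_{v_1}^{\mathrm{ss}}$.
\end{lem}

\begin{proof}
The group $U(V_0)$ has the same derived and adjoint groups as $\mathbb H^\times$, where $\mathbb H$ is the quaternion division algebra over $F_{v_1}$. The first claim follows by applying (P3) to the trivial representation of the adjoint group.

If $\omega\ne1$, it is non-trivial on the elements $\diag(z^{-1},z)$ of $\SU(V_0)=\SL_1(\mathbb H)$. An irreducible representation of $\mathbb H^\times$ containing $\omega|_{\SU(V_0)}$ is then not a character, so its parameter is irreducible. Its projective image is therefore finite and is non-trivial on inertia. By (P3), the same holds for $\phi_\omega$, whose determinant is unitary. Since the $\chi_i$ are unramified, the claim follows.
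\end{proof}

\subsection{Monodromy}
\begin{prop}\label{prop:mono}
All blocks of the $\tau_i$ at $w_0$ have length at most $m$. If $\omega=1$, all blocks at $v_1$ have length at most $2$.
\end{prop}

\begin{proof}
Let $(v,r)$ be $(v_0,m)$ or $(v_1,2)$. Then $\pi_v$ has a vector fixed by the parahoric subgroup $\GL_2(\mc O_D)$ or $K'_{v_1}$. Over the maximal unramified extension of $F_v$, this parahoric becomes the stabilizer in $\GL_n$ of a lattice chain of period $r$. We use shtukas with this parahoric at $v$ and sufficiently deep level elsewhere. Let $\gamma$ lie in the inertia group at $v$.

The local model for the standard representation of $\GL_n$, or for its dual, is the scheme of compatible lines in the lattice chain or its dual. It is semistable, with local equations $X_1\cdots X_j=\varpi$ for $j\le r$. So its nearby cycles have at most $r$ non-zero cohomology sheaves, and inertia acts trivially on them \cite{Ill}. Hence $(\gamma-1)^r=0$ on the complex of nearby cycles. Nearby cycles commute with convolution, compatibly with inertia \cite{Gai,Zhu}. For a tensor product of two of these representations, $\gamma$ thus acts as a product of two commuting operators as above, and $(\gamma-1)^{2r-1}=0$.

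Let $U$ be the representation of ${}^LG$ induced from the standard representation of $\GL_n$. Satake sheaves on $\Sht$ are smooth pullbacks from the local Hecke stack. By (P4),
\begin{equation}\label{eq:nilp}
(\gamma-1)^{2r-1}=0\quad\text{on}\quad H_{\{1\},U\otimes U^\vee}=H_{\{1,2\},U\boxtimes U^\vee}.
\end{equation}
Put $\tilde\sigma=\sigma\oplus\sigma^\vee$. For $g,g'\in\Gal_E$, consider the excursion operator defined by the unit and counit of $U$ and by the element $(g,1)(\gamma,\gamma)^j(g',1)$. Its eigenvalue on our summand is $\tr\tilde\sigma(g\gamma^jg'\gamma^{-j})$. So \eqref{eq:nilp} gives
\[
\tr\Big(\tilde\sigma(g)\cdot(\Ad\tilde\sigma(\gamma)-1)^{2r-1}\big(\tilde\sigma(g')\big)\Big)=0.
\]
The algebra spanned by $\tilde\sigma(\Gal_E)$ is semisimple, so the trace form on it is non-degenerate. Hence $(\Ad\gamma-1)^{2r-1}$ kills this algebra and its quotients $\End(\tau_i)$. Choose $\gamma$ acting as the exponential of a non-zero multiple of the monodromy operator. A block of length $a$ in $\tau_i$ gives a Jordan block of size $2a-1$ in $\End(\tau_i)$, so $a\le r$.
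\end{proof}

\subsection{Eisenstein Series}
Let $G^+$ be the unitary group of the sum of $V$ and a hyperbolic plane over $B$. It has $F$-rank one and Levi subgroup $B^\times\times G$.

\begin{prop}\label{prop:eis}
Let $\tau\nu^x$ be a constituent of $\sigma$ with $x=\max x_i$. Let $\rho$ be a unitary automorphic representation of $B^\times$ whose Satake parameters are those of $\tau[\kappa]$, where $\kappa\dim\tau=m$. Put $z_0=x+(\kappa+1)/2$. Then for every place $v$, the representation $\rho_v\nu^{z_0}\rtimes\pi_v$ of $G^+_v$ has an irreducible unitary quotient.
\end{prop}

\begin{proof}
Note that $x\ge0$, since $\sigma$ is conjugate self-dual. Let $M(z)$ be the global intertwining operator on $\rho\nu^z\rtimes\pi$, and let $\Sigma$ be a large finite set of places. On vectors that are spherical outside $\Sigma$, the Gindikin--Karpelevich formula expresses $M(z)$ as $\bigotimes_{v\in\Sigma}M_v(z)$ times
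\[
\frac{L^\Sigma(z,\tau[\kappa]\otimes\sigma^\vee)}{L^\Sigma(z+1,\tau[\kappa]\otimes\sigma^\vee)}\cdot
\frac{L^\Sigma(2z,\tau[\kappa],\mathrm{As})}{L^\Sigma(2z+1,\tau[\kappa],\mathrm{As})},
\]
where $\mathrm{As}$ is an Asai representation. By purity, all these Euler products except the first numerator converge absolutely at $z_0$. That numerator is
\[
\prod_i\ \prod_{j=0}^{\kappa-1}L^\Sigma(z-z_0+1+j+x-x_i,\ \tau\otimes\tau_i^\vee).
\]
At $z=z_0$ every argument is at least $1$, so no factor vanishes \cite{Del}. The factor $L^\Sigma(z-z_0+1,\tau\otimes\tau^\vee)$ has a pole. The local operators cannot cancel it: for a suitable section $f$ supported in the open cell, $M_v(z)f(1)$ is a non-zero constant.

So $M(z)$ has a pole at $z_0>0$. The residues of the Eisenstein series at $z_0$ are then square-integrable and not all zero \cite[I.4.11, IV.1, IV.3]{MW}. They form a non-zero unitarizable quotient of $\rho\nu^{z_0}\rtimes\pi$. Take the local components of an irreducible summand.
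\end{proof}

\subsection{Some Non-Unitary Representations}
We work at $v_1$, with the unitary groups whose anisotropic kernel is $V_0$. Put $\mc N=\{\nu^y:y\in\frac12+\Z\}$.

\begin{prop}\label{prop:nonunitary}
Let $\mu\ge2$ and $d\ge4$ be even. Let $\Pi_1$ be an irreducible subquotient of $\xi_1\times\dots\times\xi_j\rtimes1$, where $j\ge0$ and the characters $\xi_i$ are not in $\mc N$. Let $\Pi$ have the Langlands data of $\Pi_1$ together with $\mu-1$ copies of $\nu^{1/2}$ and $\mu$ copies of each of $\nu^{3/2},\dots,\nu^{(d-1)/2}$. Then $\Pi$ is not unitary.
\end{prop}

\begin{proof}
Let $\Pi'$ be obtained by adding two more copies of $\nu^{1/2}$ to the data of $\Pi$. By repeated use of Lemma \ref{lem:langlands}, $\Pi'$ is a subquotient of both
\[
I=1_{\GL_2}\rtimes\Pi\qquad\text{and}\qquad
I'=\underbrace{1_{\GL_d}\times\dots\times1_{\GL_d}}_{\mu/2}\times\,\nu^{1/2}\rtimes\Pi_1 .
\]
We view the constituents of minimal Jacquet modules as words whose letters are characters of $E_{v_1}^\times$.

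Suppose that $\Pi$ is unitary. Then $I$ is unitary, hence semisimple, so $\Pi'$ embeds in $I$. By Frobenius reciprocity, $\Pi'$ has a word beginning with $(\nu^{-1/2},\nu^{1/2})$.

The geometric lemma describes the words of $I'$. Cut each copy of the word $(\nu^{-(d-1)/2},\dots,\nu^{(d-1)/2})$ into two possibly empty pieces, and reverse and invert the second piece. Then shuffle all the pieces with one letter $\nu^{\pm1/2}$ and a word of $\Pi_1$. Every non-empty piece begins with $\nu^{-(d-1)/2}$, which is not $\nu^{\pm1/2}$. No letter of a word of $\Pi_1$ lies in $\mc N$. So no word of $I'$ begins with $(\nu^{-1/2},\nu^{1/2})$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ram}}
Suppose that $\pi_{v_0}$ is as in \eqref{eq:compl}. By (P3),
\begin{equation}\label{eq:v0}
\sigma_{w_0}^{\mathrm{ss}}=\chi\nu^s[m]\oplus\chi\nu^{-s}[m].
\end{equation}

\smallskip\noindent\underline{Step 1: $2s$ is an integer.}
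By (P2), all local exponents of $\tau_i\nu^{x_i}$ lie in $x_i+\frac12\Z$. By \eqref{eq:v1} and Lemma \ref{lem:omega}, some $x_i$ lies in $\frac12\Z$. By \eqref{eq:v0}, every $x_i$ lies in $\pm s+\frac12\Z$.

\smallskip\noindent\underline{Step 2: the block containing the largest exponent.}
The largest exponent in \eqref{eq:v0} is $y=s+(m-1)/2$, and it occurs once. It is the top exponent of a block of some length $a$ in a constituent $\tau\nu^x$. Thus
\[
x=s+(m-a)/2,
\]
and $a\le m$ by Proposition \ref{prop:mono}. We claim that $a\ge2$.

Suppose that $a=1$, so that $x=y$. Every block of $\tau_i\nu^{x_i}$ has an exponent that is at least $x_i$. Hence $x=\max x_i$, and $\tau$ has no other block at $w_0$. So $\tau$ is a character with $\tau_{w_0}=\chi$. Apply Proposition \ref{prop:eis} with $\rho=\tau\circ\Nrd$ and $\kappa=m$, so that $z_0=m+s$. It shows that the Langlands quotient of
\[
\chi\nu^{m+s}\times\chi\nu^s\times\chi\nu^{-s}\times\chi'\nu^{-m-s}
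\]
is a unitary representation of $\GL_4(D)$, for some unitary character $\chi'$. In Theorem \ref{thm:tadic}, a string containing the exponent $m+s$ also contains $s-m$. But $s-m$ is not among $\pm s,\pm(m+s)$, since $0<s<m/2$. This proves the claim.

\smallskip\noindent\underline{Step 3: the shape of $\sigma$.}
Put $d=2x+1=m-a+1+2s$, which is an integer by Step 1. Let $w$ lie over a split place at which everything is unramified. Then $\sigma_w$ gives the Langlands data of a unitary representation of $\GL_n(E_w)$, and it contains $\tau_w\nu^x$. A string in Theorem \ref{thm:tadic} (for $D=E_w$) with exponents in $\frac12\Z$ is centred at $0$. So $\sigma_w$ contains $\tau_w[d]$, and
\[
2m\ \ge\ d\dim\tau\ \ge\ da\ \ge\ a(m+2-a)\ =\ 2m+(a-2)(m-a)\ \ge\ 2m.
\]
Equality holds throughout. The places $w$ have density one in $E$, so Chebotarev's theorem gives
\begin{equation}\label{eq:shape}
s=\tfrac12,\qquad\sigma=\tau[d],\qquad\dim\tau=a,\qquad\{a,d\}=\{2,m\}.
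\end{equation}
This proves the theorem for odd $m$. From now on $m$ is even, so $a$ and $d$ are both even. By \eqref{eq:shape}, $\tau$ is conjugate self-dual.

\smallskip\noindent\underline{Step 4: parity at $v_1$.}
All multiplicities of inertia in $\sigma_{v_1}^{\mathrm{ss}}$ are divisible by $d$. By Lemma \ref{lem:omega}, $\omega=1$. By \eqref{eq:v1} and Proposition \ref{prop:mono}, $\tau_{v_1}$ is a sum of blocks $\xi$ and $\xi\otimes\St_2$ with $\xi$ unitary and unramified. Let $\mu$ be the number of blocks equal to the trivial character. As $d$ is even, the constituents of $\sigma_{v_1}^{\mathrm{ss}}$ that lie in $\mc N$ form exactly $\mu$ copies of $1[d]$. In particular $\mu\ge1$, because $\nu^{1/2}$ occurs in $\phi_\omega$.

We claim that $\mu$ is even. Let $f$ be a Frobenius element in the Weil group of $F_{v_1}$, and put $C=\tau(f^2)$. Since $\tau$ is irreducible and conjugate self-dual, its space has a non-degenerate $C$-invariant bilinear form satisfying $(u',u)=\varepsilon(u,Cu')$ for a sign $\varepsilon$ \cite[\S3]{GGP}. Taking determinants gives $\det(\varepsilon C)=1$. Since $\dim\tau$ is even, $\det C=1$. The eigenvalues of $C$ are stable under inversion. So $-1$ has even multiplicity, and then so does $1$. The multiplicity of $1$ is $\mu$, since the blocks of length two have no eigenvalue of absolute value $1$.

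\smallskip\noindent\underline{Step 5: the contradiction.}
Arrange the $\chi_i$ in \eqref{eq:v1} so that their exponents are non-negative and decreasing. The representation $\pi_{v_1}$ is $K'_{v_1}$-spherical. Its Langlands data consist of the $\chi_i$ of positive exponent and the spherical constituent of the principal series of the others. Indeed, let $q_1$ be the residue cardinality of $F_{v_1}$. The long intertwining operator multiplies the spherical vector by a product of factors $(1-q_1^{-j}X)/(1-X)$ with $j\in\{2,3\}$ and $|X|<1$ \cite[Theorem 3.1]{Cas}, and these do not vanish. (The two special nodes of the local Dynkin diagram have the same parameter $q_1^3$.)

By Step 4, the part of these data in $\mc N$ consists of $\mu-1$ copies of $\nu^{1/2}$ and $\mu$ copies of each $\nu^j$ with $3/2\le j\le(d-1)/2$. If $d\ge4$, Proposition \ref{prop:nonunitary} says that $\pi_{v_1}$ is not unitary, which is absurd.

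So $d=2$ and $\dim\tau=a=m$. Then $\tau$ is a twist of the Steinberg representation at $w_0$, and by conjugate self-duality also at $\bar w_0$. By the global Jacquet--Langlands correspondence \cite{BR}, it comes from an automorphic representation $\rho$ of $B^\times$ with the same local components at all other places. Apply Proposition \ref{prop:eis} with $\kappa=1$ and $z_0=3/2$. The representation $\rho_{v_1}$ is tempered. The exponents of the $\chi_i$ are at most $1$, because the blocks of $\tau_{v_1}$ have length at most $2$. Hence $\rho_{v_1}\nu^{3/2}\rtimes\pi_{v_1}$ is a quotient of a standard module, and its Langlands quotient $\Pi$ is unitary.

The data of $\Pi$ contain $\mu-1$ copies of $\nu^{1/2}$ and $\mu$ copies of $\nu^{3/2}$. The cuspidal support of the remaining data does not meet $\mc N$. This contradicts Proposition \ref{prop:nonunitary} with $d=4$. \qed

\part{An Explicit Family}

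\section{A Simply Transitive Lattice}\label{sec:lattice}

From now on, $q$ is a prime power, $n=2m\ge4$, and $Q=q^n$.

\subsection{The Group}
Let $\tilde R=\F_Q[\varphi^{\pm1}]$, with $\varphi a=a^q\varphi$, and let $R=\F_Q[\varphi^{\pm2}]$. Put $t=\varphi^n$. Then $R$ is a cyclic Azumaya algebra of degree $m$ over its centre $\mc O=\F_{q^2}[t^{\pm1}]$. Let $E=\F_{q^2}(t)$ and $B=R\otimes_{\mc O}E$. This division algebra is ramified only at $t=0$ and $t=\infty$. Its completion at the place $w_0$ given by $t=0$ is $D=\F_Q((\varphi^2))$.

Define an anti-involution on matrices over $\tilde R$ by $(C\varphi^j)^*=\varphi^{-j}C^T$ for $C$ with entries in $\F_Q$. With $b$ and $\Phi$ as in \eqref{eq:gens}, put
\[
A=\diag(b,-b^{-1}),\qquad h=A\varphi-\varphi^{-1}A,\qquad\Theta=\Phi^2=\diag(b^{q-1},b^{1-q})\varphi^2 .
\]
Then
\begin{equation}\label{eq:h}
h^*=-h,\qquad h=\varphi^{-1}A(\Theta-1).
\end{equation}
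So $\iota(g)=h^{-1}g^*h$ is an involution of $M_2(B)$. On $E$, it inverts $t$ and acts on $\F_{q^2}$ by $a\mapsto a^q$. Its fixed field $F$ is a rational function field over $\F_q$, and $E=F\F_{q^2}$. A place of $F$ is split if its degree is even and inert otherwise. The places $t=0,\infty$ lie over a place $v_0$ of degree $2$.

Let $G$ be the $F$-group of $g\in M_2(B)$ with $\iota(g)g=1$. If $\beta$ is the upper left entry of $h$, then $G$ is the unitary group of the form $\beta^{-1}u^*hu'$ on $B^2$. This form is Hermitian for the involution $c\mapsto\beta^{-1}c^*\beta$ of $B$. Define
\[
\Gamma=\{g\in\GL_2(R):\ g^*hg=h,\quad g-1\in M_2(R)(\Theta-1)\}.
\]
This is a group, because $M_2(R)(\Theta-1)$ is a left ideal. For $v\ne v_0$, the same integrality and congruence conditions over the completion $R_v$ define a compact open subgroup $K_v\subseteq G_v$. We have $\Gamma=G(F)\cap\prod_{v\ne v_0}K_v$.

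Put $t_1=N_{\F_Q/\F_{q^2}}(b)^{1-q}$. It has order $q+1\ge3$. So $t=t_1$ and $t=t_1^{-1}$ are distinct inert places $v_1,v_2$, both of degree $1$.

\begin{lem}\label{lem:local}
The group $G$ satisfies Assumption \ref{a:main}, and $K_{v_1}$ is the subgroup appearing in Theorem \ref{thm:ram}. For $v\ne v_0,v_1,v_2$, the group $K_v$ is hyperspecial.
\end{lem}

\begin{proof}
For $c\in\F_Q$, the element $c\varphi^2\in B$ has reduced characteristic polynomial $Z^m-N_{\F_Q/\F_{q^2}}(c)t$. Hence
\[
\Nrd(1-\Theta)=(1-t/t_1)(1-tt_1).
\]
By \eqref{eq:h}, we also have $\iota(M_2(R))=(\Theta-1)^{-1}M_2(R)(\Theta-1)$.

For $v\ne v_0,v_1,v_2$, the element $\Theta-1$ is a unit of $M_2(R_v)$. So $K_v$ is the unitary group of an $\iota$-stable Azumaya order, and is hyperspecial.

At $v_1$, write $M_2(R_{v_1})=\End(\mc L)$ for a lattice $\mc L\subset E_{v_1}^n$. The involution $\iota$ is adjoint to a Hermitian form, and
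\[
\End(\mc L^\#)=\iota(\End\mc L)=\End((\Theta-1)^{-1}\mc L).
\]
As $v_1$ is unramified, we can rescale the form so that $\mc L^\#=(\Theta-1)^{-1}\mc L$. Then $\mc L^\#/\mc L$ has length one. The discriminant has odd valuation and $n$ is even, so $G_{v_1}$ is not quasi-split. Finally, $g-1\in\End(\mc L)(\Theta-1)$ means exactly that $(g-1)\mc L^\#\subseteq\mc L$.
\end{proof}

\subsection{The Generators}
Let $\Phi$ act on $\F_Q^2$ by the semilinear map $(x,y)\mapsto(b^{-1}y^q,bx^q)$. For $u=(x,y)^T\ne0$, put
\[
f(u)=\det(u,\Phi u)=bx^{q+1}-b^{-1}y^{q+1}.
\]
This is non-zero, because $b^2$ is not a $(q+1)$-th power in $\F_Q$. So the matrix $P_\ell$ of \eqref{eq:gens} is well defined. It is the projection onto $\ell$ along $\Phi\ell$, and therefore $\Phi P_\ell\Phi^{-1}=P_{\Phi\ell}$. Put
\[
s_\ell=r_\ell\Phi=1+P_\ell(\Theta-1)\in M_2(R).
\]

\begin{lem}\label{lem:gens}
We have $r_\ell^2=1$, $\ s_\ell s_{\Phi^{-1}\ell}=\Theta$, and $s_\ell\in\Gamma$.
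\end{lem}

\begin{proof}
Write $P=P_\ell$ and $P^\pm=P_{\Phi^{\pm1}\ell}$. The image of $P^+$ is $\Phi\ell$ and the image of $1-P^-$ is $\ell$. So $PP^+=0$ and $(1-P)(1-P^-)=0$. Therefore
\[
r_\ell^2=PP^+\Phi^2+P(1-P^+)+(1-P)P^-+(1-P)(1-P^-)\Phi^{-2}=1.
\]
Since $s_{\Phi^{-1}\ell}=\Phi^{-1}s_\ell\Phi$, we get $s_\ell s_{\Phi^{-1}\ell}=r_\ell^2\Phi^2=\Theta$. Also $s_\ell$ is invertible, and it visibly satisfies the congruence in the definition of $\Gamma$.

It remains to show that $s_\ell$ preserves $h$. Let $u$ span $\ell$, and put $\alpha=u^T\varphi^{-1}Au=\varphi^{-1}f(u)$ and $Y=u\alpha^{-1}u^T$. Then $Y\varphi^{-1}A=P$, so $s_\ell=1+Yh$ by \eqref{eq:h}. From $u^Thu=\alpha^*-\alpha$ we get $Y^*hY=Y-Y^*$. Hence
\[
s_\ell^*hs_\ell=(1-hY^*)h(1+Yh)=h+h(Y-Y^*-Y^*hY)h=h.\qedhere
\]
\end{proof}

\subsection{Simple Transitivity}
We identify $\GL_2(D)/\GL_2(\mc O_D)$ with the set of right $\mc O_D$-lattices in $D^2$, and put $\mc M_0=\mc O_D^2$.

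\begin{prop}\label{prop:transitive}
The $s_\ell\mc M_0$ are the $Q+1$ maximal sublattices of $\mc M_0$. The group $\Gamma$ acts simply transitively on the set of lattices.
\end{prop}

\begin{proof}
By Lemma \ref{lem:gens}, $\mc M_0\supseteq s_\ell\mc M_0\supseteq\Theta\mc M_0=\mc M_0\varphi^2$. The image of $s_\ell\mc M_0$ in $\mc M_0/\mc M_0\varphi^2=\F_Q^2$ is the image of $1-P_\ell$, namely $\Phi\ell$. This proves the first claim. So the orbit of $\mc M_0$ is closed under passing to sublattices. It contains all $\Theta^{-j}\mc M_0$, and hence every lattice.

Suppose that $g\in\Gamma$ fixes $\mc M_0$. Then $g$ and $g^{-1}$ involve only non-negative powers of $\varphi$, and $g^*$ only non-positive ones. Thus $hg^{-1}=g^*h$ has degree at most $1$ in $\varphi$. The leading coefficient of $h$ is invertible, so $g^{-1}$ is constant. But a non-zero element of $M_2(R)(\Theta-1)$ involves at least two powers of $\varphi$. Hence $g=1$.
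\end{proof}

Define the degree of the lattice $g\mc M_0$ to be the $t$-adic valuation of $\Nrd g$. Homothety by $\varphi^2$ changes it by $2$. So the Bruhat--Tits tree $\mc T$ of $\GL_2(D)$ has as vertices the lattices of degree $0$ and $1$, with edges given by inclusion.

Let $\Gamma^0\subset\Gamma$ be the subgroup of elements of degree $0$. It acts simply transitively on each side of $\mc T$. As $\mc T$ is connected, $\Gamma^0$ is generated by the elements $s_\ell s_{\ell'}^{-1}=r_\ell r_{\ell'}$. Since the $r_\ell$ are odd in $\varphi$, it has index two in
\[
\Lambda=\langle r_\ell:\ell\in\mathbb P^1(\F_Q)\rangle\subset\GL_2(\tilde R).
\]
Fix $\ell_0$. For $g\in\Gamma^0$, label the vertex $g\mc M_0$ by $g$ and the vertex $gs_{\ell_0}\mc M_0$ by $gr_{\ell_0}$. Then $gs_\ell\mc M_0$ has label $gr_\ell$. This identifies $\mc T$, equivariantly for $\Gamma^0$, with the Cayley graph of $\Lambda$ with respect to the $r_\ell$.

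\section{The Graphs}\label{sec:graphs}

\subsection{The Spectrum}
For a non-zero ideal $\mf n\subset\mc O$, let $\Gamma(\mf n)$ and $\Gamma^0(\mf n)$ be the kernels of reduction modulo $\mf nM_2(R)$ on $\Gamma$ and $\Gamma^0$.

\begin{thm}\label{thm:graphs}
Let $\mf n$ be prime to $t-t_1$. If $4\mid n$, then $\Gamma^0(\mf n)\backslash\mc T$ is a Ramanujan graph. If $n\equiv2\pmod4$, every eigenvalue $\lambda$ with $2\sqrt Q<|\lambda|<Q+1$ satisfies $|\lambda|=(q+q^{-1})\sqrt Q$.
\end{thm}

\begin{proof}
We have $\Gamma(\mf n)=G(F)\cap K(\mf n)$, where $K(\mf n)\subset G(\A^{v_0})$ is compact open with factor $K_{v_1}$ at $v_1$. So $\Gamma(\mf n)\backslash G_{v_0}$ is an open and closed $G_{v_0}$-orbit in $G(F)\backslash G(\A)/K(\mf n)$. By Lemma \ref{lem:local}, Theorem \ref{thm:ram} applies to every spherical constituent of $L^2(\Gamma(\mf n)\backslash G_{v_0})$.

Let $T$ be the Hecke operator that sums a function over maximal sublattices. Extend functions on the degree $0$ vertices of $\Gamma^0(\mf n)\backslash\mc T$ by zero to the remaining $\Gamma(\mf n)$-orbits of lattices. This identifies the square of the adjacency operator with a restriction of $TT^*$. So each non-zero $|\lambda|$ is the absolute value of the eigenvalue of $T$ on some spherical constituent.

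On the spherical constituent of $\chi_1\times\chi_2$, that eigenvalue is $\sqrt Q\,(\chi_1(\varphi^2)+\chi_2(\varphi^2))$, and $\nu(\varphi^2)=q^{-2}$. Its absolute value is at most $2\sqrt Q$ in the tempered case. It is $Q+1$ for a character, and $(q+q^{-1})\sqrt Q$ for \eqref{eq:compl} with $s=1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $v$ be a place of $F$ of degree $e\ge3$, and let $\mf p\subset\mc O$ be the product of the primes above it. By Lemma \ref{lem:local}, reduction modulo $\mf p$ maps $K_v$ onto $\GL_n(q^e)$ if $e$ is even, and onto $U_n(q^e)$ if $e$ is odd. Let $H_e$ and $\Delta$ be the image and the kernel of the resulting map $\Gamma^0\to\hat L_e$.

The derived group of $G$ is simply connected and is non-compact at $v_0$. By strong approximation \cite{Pra}, $H_e$ contains $L_e$.

\smallskip\noindent\underline{Statement (1).}
The reduced norm of $g\in\Gamma^0$ is a unit of $\mc O$ of degree $0$ and of norm $1$ over $F$. So it is a $(q+1)$-th root of unity. If $\gcd(n,q+1)=1$, it is the $n$-th power of another such root. If $2n\mid e$, it is an $n$-th power in $\F_{q^e}$, because every element of $\F_{q^2}$ is an $n$-th power in $\F_{q^{2n}}$. In both cases the image of $g$ lies in $L_e$.

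\smallskip\noindent\underline{Statement (2).}
Let $S$ be the image of $\{r_\ell r_{\ell_0}\}=\{s_\ell s_{\ell_0}^{-1}\}$. We first check that $|S|=Q+1$. Suppose that $s_\ell\equiv zs_{\ell'}\pmod{\mf p}$ with $z\in\mc O/\mf p$. The ring $R$ is free over $\F_Q[t^{\pm1}]$ with basis $1,\varphi^2,\dots,\varphi^{n-2}$, and $n\ge4$. Comparing coefficients of $1$ gives $1-P_\ell\equiv z(1-P_{\ell'})$. Taking traces gives $z=1$, and so $\ell=\ell'$.

The graph $\Delta\backslash\mc T$ has two copies of $H_e$ as its vertex set, and $g$ in the first is joined to $gS$ in the second. It is connected and is covered by $\Gamma^0(\mf p)\backslash\mc T$. So it is Ramanujan by Theorem \ref{thm:graphs}. Its eigenvalues are, up to sign, the singular values of $\sum_{s\in S}\rho(s)$ as $\rho$ runs over the irreducible representations of $H_e$. By connectedness, only the trivial representation gives the value $Q+1$. This proves (2).

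\smallskip\noindent\underline{Statement (3).}
Conjugation by $r_\ell$ is an automorphism of $M_2(R)$. It acts on $E$ by the involution $\theta$ that fixes $t$ and is non-trivial on $\F_{q^2}$. This preserves $F$, and $F^\theta=\F_q(t+t^{-1})$.

Write $e=2f$ with $f\ge2$. We choose $v$ to be fixed by $\theta$, as follows. Let $\zeta$ have order $q^f-1$ if $f$ is odd and $q^f+1$ if $f$ is even. Let $w$ be the place $t=\zeta$ of $E$. It has degree $f$ over $\F_{q^2}$.
\begin{itemize}
\item If $f$ is odd, then $w$ is fixed by $\theta$. It is not fixed by $\iota$, since $\zeta$ has odd degree $f>1$ over $\F_q$ and so is not conjugate to $\zeta^{-1}$.
\item If $f$ is even, then $\zeta^{-1}=\zeta^{q^f}$ is conjugate to $\zeta$ over $\F_{q^2}$, so $w$ is fixed by $\iota\theta$. It is not fixed by $\iota$, since inert places have odd degree over $\F_{q^2}$.
\end{itemize}
In both cases, the place $v$ below $w$ is split, has degree $e$, and is fixed by $\theta$.

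Hence $\Delta$ is normal in $\Lambda$. By the end of \S\ref{sec:lattice}, the Ramanujan graph $\Delta\backslash\mc T$ is the Cayley graph of $\Lambda/\Delta$ with respect to the $Q+1$ involutions $r_\ell$. The group $\Lambda/\Delta$ contains $H_e$ with index two.

Finally, $F/F^\theta$ ramifies only at $t=\pm1$, so $\theta$ acts non-trivially on the residue field of $v$. Up to an element of $\hat L_e$, each $r_\ell$ therefore acts on $L_e$ as a non-trivial field or graph-field automorphism. So $L_e$ has trivial centralizer in $\Lambda/\Delta$, and this group is almost simple. \qed

\end{document}
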